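\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[page]{appendix}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cla}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\im}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\inn}{in}
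\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Exponential dynamical localization and H\"older continuity of the density of states for the Anderson-Bernoulli model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Anderson model on $\Z^d$, in any dimension, with a Bernoulli potential or any other nondegenerate i.i.d.\ potential that has a finite moment of some positive order. Near the bottom of the spectrum we prove Anderson localization, exponential dynamical localization in expectation, and H\"older continuity of the integrated density of states. The same conclusions hold wherever the starting hypothesis of multi-scale analysis is satisfied. No a priori Wegner estimate is assumed, and the discrete unique continuation principles of earlier works are not used. Instead, we assign an integer index to each resonant region, and show that fresh randomness around the region brings this index to zero.
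\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results and background}

Let $H=-\Delta+\delta V$ act on $\ell^2(\Z^d)$, where $\delta>0$, $\Delta u(x)=\sum_{\|y-x\|_1=1}(u(y)-u(x))$, and the values $V(x)$ are independent with law $\mu$. We assume throughout that $\mu$ is not a point mass and that
\begin{equation}\label{eq:moment}
\int|v|^\kappa\,d\mu(v)<\infty\quad\text{for some }\kappa\in(0,1].
\end{equation}
The Anderson-Bernoulli model is the case $\supp\mu=\{0,1\}$. We write $|x|$ for the sup norm of a lattice point, $\one_A$ for an indicator function, and $\|u\|_A$ for the $\ell^2$ norm on $A$. The density of states measure is $\nu(J)=\E\langle\one_0,\one_J(H)\one_0\rangle$.

\begin{defn}\label{def:SL}
We call $H$ \emph{strongly localized} in a compact interval $I$ if there are $c,C>0$ for which the following hold.
\begin{enumerate}
\item[(a)] Almost surely, the spectrum in $I$ is pure point, and every polynomially bounded solution of $Hu=Eu$ with $E\in I$ is $O(e^{-c|x|})$.
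\item[(b)] For all $x,y\in\Z^d$, with the supremum taken over Borel functions,
\[
\E\sup_{|f|\le1}\big|\langle\one_x,f(H)\one_I(H)\one_y\rangle\big|\le Ce^{-c|x-y|}.
\]
\item[(c)] For all $E\in I$ and $\eta>0$, we have $\nu([E-\eta,E+\eta])\le C\eta^c$.
\end{enumerate}
\end{defn}

\begin{theorem}\label{thm:main}
Let $d\ge1$, $\delta>0$ and $\inf\supp\mu=0$. Then $H$ is strongly localized in $[0,\lambda_*]$ for some $\lambda_*>0$.
\end{theorem}

At weak and at large disorder we obtain explicit ranges of energies.

\begin{theorem}\label{thm:range}
\begin{enumerate}
\item[(i)] Let $d\ge3$ and let $\mu$ have bounded support. There is $C>0$ such that, for all small $\delta$, $H$ is strongly localized in every compact subinterval of $(-\infty,\,\delta\,\E V(0)-C\delta^2]$.
\item[(ii)] For each $d\ge1$ there is $p_0>0$ with the following property. If no atom of $\mu$ has mass greater than $p_0$, then for all large $\delta$, $H$ is strongly localized in every compact interval.
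\end{enumerate}
\end{theorem}

Thus for the symmetric Bernoulli law in $d\ge 3$ and small $\delta$, one can take $\lambda_*=\delta/2-C\delta^2$.

When $\mu$ is regular, localization at spectral edges and at large disorder is classical. It follows from multi-scale analysis \cite{FS83,CKM87,vDK89} or from fractional moments \cite{AM93}; see \cite{AW15} for bounds of type (b). For singular laws in $d=1$, Carmona, Klein and Martinelli \cite{CKM87} proved (a) and (c) under \eqref{eq:moment}, and Ge and Zhao \cite{GZ20} later obtained (b) for bounded potentials.

In higher dimensions the first Bernoulli result is that of Bourgain and Kenig \cite{BK05} in the continuum, which Germinet and Klein \cite{GK13} extended to general bounded laws. Their method combines free sites, Sperner's lemma and unique continuation. On the lattice, (a) was proved near the edge by Ding and Smart \cite{DS20} for $d=2$, by Li and Zhang \cite{LZ22} for $d=3$, and recently by Li, Liu and Zhang \cite{LLZ26} for all $d\ge2$ and compactly supported $\mu$. Each of these three papers rests on a new discrete unique continuation principle. Hurtado \cite{Hur26} treated non-stationary potentials in $d=3$.

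In those works the failure probability at scale $L$ is bounded by a fixed negative power of $L$. Accordingly, the dynamical statement of \cite[Theorem 1.1]{LLZ26} is that
\[
\E\sup_{t}\big\|(1+|X|)^{bd}e^{-\im tH}\one_{[0,\lambda_*]}(H)\one_0\big\|^s<\infty
\qquad\text{for }0<s<\frac{c_d}{b+1/2},
\]
where $X$ is the position operator. Property (b) gives this for all $b$ and $s$, and is the same bound that one has for regular laws. As for the density of states of the Bernoulli model in $d\geq2$, the moduli of continuity known to us are powers of $1/|\log\eta|$ \cite{CS83,GK13}. To our knowledge, (b) and (c) are new for this model in every $d\ge2$, and (a) is new for unbounded singular laws.

The range in Theorem \ref{thm:range}(i) has the form found by Elgart \cite{Elg09}, following Klopp \cite{Klo02}, for regular laws; we do not identify the constant $C$. Theorem \ref{thm:range}(ii) covers every non-atomic law satisfying \eqref{eq:moment}, whatever its modulus of continuity. It also covers the uniform laws on $N\gg1$ points treated by Imbrie \cite{Imb21}, who obtained power-law bounds in place of (b) and logarithmic bounds in place of (c).

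Both theorems come from one finite-volume criterion. To state it, absorb $\delta$ into $\mu$, so that $H=-\Delta+V$. For an integer $R$, let $Q=[0,R)^d\cap\Z^d$ and $B=[-R,2R)^d\cap\Z^d$.

\begin{theorem}\label{thm:crit}
There are $p,R_0\ge1$, depending only on $d$, for which the following holds. Let $R_0\le R\le\Gamma$, and suppose that for some $a\in\R$,
\begin{equation}\label{eq:nondeg}
\mu((-\infty,a])\ge1/R,\qquad\mu([a+2/\Gamma,\infty))\ge1/R.
\end{equation}
Suppose also that for each $E$ in a compact interval $I$, with probability at least $1-R^{-p}$,
\begin{equation}\label{eq:good}
\max_B|V|\le\Gamma\quad\text{and}\quad\|u\|_Q\le\Gamma\|(H-E)u\|_B+\Gamma^{-p}\|u\|_B\ \text{ for all }u.
\end{equation}
Then $H$ is strongly localized in $I$.
\end{theorem}

\begin{rem}
The criterion holds wherever fractional moments of the resolvent decay exponentially. Suppose that $\sup_{\eta>0}\E|(H-E-\im\eta)^{-1}(x,y)|^s\le Ce^{-c|x-y|}$ on $I$ for some $s\in(0,1)$. Take $\eta=e^{-R}$ and $\Gamma=e^{\sqrt R}$, and let $u'$ be the cutoff of $u$ to the interior of $B$. Writing $u'=(H-E-\im\eta)^{-1}(H-E-\im\eta)u'$ and using Markov's inequality gives \eqref{eq:good} with the required probability for all large $R$.
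\end{rem}

\begin{rem}
We do not prove (c) at energies where the criterion fails, and Theorem \ref{thm:range}(ii) does not include two-point laws. For the latter, see Li \cite{Li22} in $d=2$.
\end{rem}

\subsection{An outline of the proof}

Fix $E$ and divide the lattice into cells of side $R$. To a set $A$ of cells we attach a quadratic form that compares the mass of a solution just outside $A$ with its mass just inside. The index $k(A)$ of this form counts the solutions that decay across the boundary of $A$. It is subadditive, and it vanishes on cells satisfying \eqref{eq:good}. Our goal is to partition the cells into mostly small sets of index zero. Once this is done, every solution grows exponentially away from the part containing the origin.

The index responds only to resonances that reach the boundary of $A$, and these are exactly the ones that the potential near that boundary can move. This is why we need no lower bound on the support of a solution. We grow each region of positive index, layer by layer, through good cells. There are three estimates.
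\begin{itemize}
\item If a decaying solution is concentrated on the next layer, changing one site removes it. The probability of this is small, but it does not depend on the size of the region.
\item If the solution is spread out, an integration by parts shows that it survives with a probability that is polynomially small in the spread.
\item If the index is large, one layer lowers it by many units.
\end{itemize}
Together these give an exponential tail for the duration of the growth. A Peierls argument then controls the merging of regions, with no loss in the exponent from one scale to the next.

Several ingredients have predecessors. Using successive annuli to lower the number of resonant eigenvalues is an idea of Imbrie \cite{Imb21}. Liu, Shi and Zhang \cite{LSZ26} developed it for a hierarchical Bernoulli model, with the cone property as the only transversality input. Our free variables are a variant of the free sites of \cite{BK05} and of the Bernoulli decomposition of \cite{AGKW09}. The integration by parts is a discrete form of a standard argument of Malliavin calculus. The counting in Section \ref{sec:rec} is modeled on the moat-growing analysis of Goemans and Williamson \cite{GW95}.

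\subsection*{Organization of remaining text}

Section \ref{sec:flux} introduces the index. Section \ref{sec:frame} states the fixed-energy estimate and reduces it to the existence of the partition. Section \ref{sec:layer} analyzes one growing region, and Section \ref{sec:rec} builds the partition. Appendix \ref{app:init} derives Theorems \ref{thm:main} and \ref{thm:range} from Theorem \ref{thm:crit}. Appendix \ref{app:loc} derives Theorem \ref{thm:crit} from the fixed-energy estimate.

\section{Flux forms}\label{sec:flux}

In Sections \ref{sec:flux}--\ref{sec:rec} we assume the hypotheses of Theorem \ref{thm:crit}, fix $E\in I$, and put $h=H-E$. Functions are complex valued.

We work on a torus $(\Z/NR\Z)^d$ with $N\ge10$, tiled by the \emph{cells} $Rz+Q$, $z\in(\Z/N\Z)^d$. The distance between two cells is the sup distance between their labels, and $z\sim z'$ means distance one. A set of cells is identified with the set of sites it covers. Let $N_r(A)$ be the set of cells within distance $r$ of $A$, and let $A^\circ=\{z:N_1(z)\subset A\}$. A cell $z$ is \emph{good} if \eqref{eq:good} holds with $z$ and $N_1(z)$ in place of $Q$ and $B$.

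\begin{defn}
For a set $A$ of cells, summing over the pairs $z\sim z'$ with $z\in A$ and $z'\notin A$, put
\[
\inn_A(u)=\sum\|u\|_z^2,\qquad\out_A(u)=\sum\|u\|_{z'}^2,\qquad\bd_A=\inn_A+\out_A.
\]
The \emph{flux form} of $A$ is
\[
q_A(u)=\Gamma^4\sum_{z\in A}\|hu\|^2_{N_1(z)}+\out_A(u)-\Gamma\inn_A(u).
\]
Let $\cD_A=\{u:hu=0\text{ on }A^\circ\}$. The \emph{index} $k(A)$ is the largest dimension of a subspace of $\cD_A$ on which $q_A$ is negative definite. We call $A$ \emph{harmless} if $k(A)=0$.
\end{defn}

\begin{lemma}\label{lem:index}
\begin{enumerate}
\item The index $k(A)$ depends only on $V|_{N_1(A)}$, and changes by at most one when $V$ is changed at one site. Every cell has index at most $R^d$. Good cells and the whole torus are harmless.
\item If $A$ and $A'$ are disjoint, then $k(A\cup A')\le k(A)+k(A')$, and
\begin{equation}\label{eq:glue}
q_{A\cup A'}(u)=q_A(u)+q_{A'}(u)+(\Gamma-1)\sum_{z\in A,\ z'\in A',\ z\sim z'}\big(\|u\|_z^2+\|u\|_{z'}^2\big).
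\end{equation}
\item There is a real orthogonal projection $P$ of rank $k(A)$, supported on $A\setminus A^\circ$ and determined by $V|_{N_1(A)}$, such that $q_A(u)\ge-3^d\Gamma\|Pu\|^2$ for all $u\in\cD_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The dependence on $V$ is clear from the definition. On the hyperplane $u(x)=0$, the function $hu$ does not involve $V(x)$, which gives the second assertion. The form $q_z$ is nonnegative on functions vanishing on $z$, so $k(z)\le R^d$. If $z$ is good, then \eqref{eq:good} gives
\[
\|u\|_z^2\le4\Gamma^2\|hu\|^2_{N_1(z)}+4\Gamma^{-2}\out_z(u),
\]
so $q_z\ge0$ once $\Gamma\ge4\cdot3^d$. For the whole torus there are no boundary terms.

(2) Identity \eqref{eq:glue} follows by comparing the terms for each pair of adjacent cells. Also $\cD_{A\cup A'}\subset\cD_A\cap\cD_{A'}$. Each of $q_A,q_{A'}$ is nonnegative on a subspace of its domain whose codimension is its index. Intersecting these subspaces gives subadditivity.

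(3) For $\phi$ in the space of restrictions of $\cD_A$ to $A\setminus A^\circ$, let $\tilde q(\phi)$ be the minimum of $q_A$ over the extensions of $\phi$ in $\cD_A$. The form $q_A+\Gamma\inn_A$ is nonnegative, and $\inn_A$ depends only on $\phi$. So the minimum is attained by an extension linear in $\phi$, and $\tilde q$ is a form with real coefficients satisfying $\tilde q(\phi)\ge-3^d\Gamma\|\phi\|^2$. It has exactly $k(A)$ negative eigenvalues: restriction is injective on a negative subspace of $q_A$, and the minimizing extension gives the reverse inequality. Let $P$ project onto the corresponding eigenvectors.
\end{proof}

We will use \eqref{eq:glue} mostly in the following form. If $N_1(A)\subset A'$ and $A'\setminus A$ is harmless, then
\begin{equation}\label{eq:mono}
q_{A'}(u)\ge q_A(u)+(\Gamma-1)\bd_A(u)\qquad\text{for all }u\in\cD_{A'}.
\end{equation}

The next lemma is a version of the cone property of \cite[Section 2]{LZ22}. It is the only continuation estimate that we need. Let $\Lambda_r(x)=\{y:|y-x|\le r\}$ and $\Lambda_r=\Lambda_r(0)$, and let $\mathbf e_1$ be the first coordinate vector.

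\begin{lemma}\label{lem:cauchy}
The map $v\mapsto(hv)|_{\Lambda_r}$ from $\ell^2(\Lambda_r+\mathbf e_1)$ to $\ell^2(\Lambda_r)$ is invertible. For $r\ge1$, its inverse has norm at most $e^{Cr}$ with probability at least $1-e^{-r}$, where $C$ depends only on $d,\mu,I$.
\end{lemma}

\begin{proof}
The equation at $x$ determines $v(x+\mathbf e_1)$ from values of $v$ with a smaller first coordinate. Hence each entry of the inverse is a sum of at most $(2d)^{2r+2}$ terms. Up to sign, each term is a product of at most $2r+1$ factors $2d+V(x)-E$ at distinct sites. By \eqref{eq:moment}, the $\kappa$-th moment of the norm is at most $e^{Cr}$. Now apply Markov's inequality.
\end{proof}

\section{General framework}\label{sec:frame}

Theorem \ref{thm:crit} is a consequence of the following estimate, as shown in Appendix \ref{app:loc}.

\begin{theorem}\label{thm:fixed}
Under the hypotheses of Theorem \ref{thm:crit}, there are $c,C,r_0>0$ such that, for each $E\in I$ and $r\ge r_0$, with probability at least $1-e^{-cr}$ every $u$ satisfies
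\begin{equation}\label{eq:fixed}
|u(0)|\le e^{Cr}\|(H-E)u\|_{\Lambda_r}+e^{-cr}\|u\|_{\Lambda_{r}}.
\end{equation}
\end{theorem}

Given a partition of the cells, join two parts when their distance is at most $3$. Let $\rho(z,z')$ be the resulting graph distance between the parts containing $z$ and $z'$.

\begin{prop}\label{prop:part}
There is $\beta>0$, depending only on $d$ and $R$, with the following property. For every $N$, on an enlarged probability space, there is a random partition of the cells into harmless sets such that
\[
\prob\big[\rho(0,y)\le|y|/12\big]\le2e^{-\beta|y|}\qquad\text{for every cell }y.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Take $N\ge10r$ and regard $\Lambda_{r+1}$ as a subset of the torus. Let $\varepsilon\in(0,1/10)$ be a constant to be chosen. Outside an event of probability exponentially small in $r$, we have $\rho(0,y)>|y|/12$ for all cells with $|y|\ge\varepsilon r/R$. We may also assume the bound of Lemma \ref{lem:cauchy} at the radii $r$ and $r'=\lceil2\varepsilon r\rceil$.

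Put $D_i=\{y:\rho(0,y)\le i\}$ and $m=\lfloor r/(50R)\rfloor$. Then $D_0\subset\Lambda_{r'}+\mathbf e_1$ and $N_1(D_m)\subset\Lambda_r$. The sets $D_i$ and $D_{i+1}\setminus D_i$ are harmless, and $N_1(D_i)\subset D_{i+1}$. If $hw=0$ on $\Lambda_r$, then \eqref{eq:mono} gives
\[
\bd_{D_{i+1}}(w)\ge q_{D_{i+1}}(w)\ge(\Gamma-1)\bd_{D_i}(w),\qquad0\le i<m.
\]
Therefore $\bd_{D_0}(w)\le C(\Gamma-1)^{-m}\|w\|_{\Lambda_r}^2$. Since $\|h(w\one_{D_0})\|\le2d\,\bd_{D_0}(w)^{1/2}$, Lemma \ref{lem:cauchy} yields
\[
|w(0)|\le Ce^{Cr'}(\Gamma-1)^{-m/2}\|w\|_{\Lambda_r}\le e^{-cr}\|w\|_{\Lambda_r},
\]
provided that $\varepsilon$ is small and $r$ is large.

For general $u$, Lemma \ref{lem:cauchy} provides $v$ with $hv=hu$ on $\Lambda_r$ and $\|v\|\le e^{Cr}\|hu\|_{\Lambda_r}$. Apply the last display to $w=u-v$.
\end{proof}

\section{Lowering the index}\label{sec:layer}

In this section and the next, the constants $c,C$ depend only on $d$. In particular they do not depend on $p$, which is chosen afterwards. We write $X\lesssim Y$ for $X\le\Gamma^CY$, and $X\asymp Y$ when both $X\lesssim Y$ and $Y\lesssim X$. Since $R\le\Gamma$, this notation absorbs fixed powers of $R$.

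\subsection{Free variables and a growing region}

Let $v$ be the quantile function of $\mu$ on $(0,1)$, regarded as a function on $\R/\Z$. Let $(U_x)$ be independent and uniform on $\R/\Z$. Let $(\xi_z)$, indexed by cells, be independent of these and of each other, and uniform on $\Omega=Q\times\Z/R\Z$. For a site $x$ in the cell $z$, set
\[
V(x)=\begin{cases}v(U_x+i/R)&\text{if }\xi_z=(x-Rz,i),\\ v(U_x)&\text{if $\xi_z$ selects another site.}\end{cases}
\]
For each fixed $\xi$, this potential is i.i.d.\ with law $\mu$. Fix a letter $\omega_0\in\Omega$ with $i=0$. By \eqref{eq:nondeg}, the values $v(U_x+i/R)$ almost surely include one that is at most $a$ and one that is at least $a+2/\Gamma$. Hence:
\begin{quote}
(F) For every site $x$ of a cell $z$, replacing $\xi_z=\omega_0$ by a suitable letter changes $V$ only at $x$, and changes it by at least $1/\Gamma$.
\end{quote}
Call a cell \emph{bad} if it fails to be good for some choice of $\xi$. This depends only on $U$.

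The \emph{clusters} of a set of cells are its connected components, when cells at distance at most $3$ are joined. Fix $U$, a set $\cC$ containing all bad cells, and the values of $\xi$ on $N_1(\cC)$. The remaining $\xi_z$ are independent and uniform. Starting from a union $A_0$ of clusters of $\cC$, define
\begin{equation}\label{eq:grow}
A_{t+1}=N_2(A_t)\cup\{\text{the clusters of $\cC$ within distance $3$ of }N_2(A_t)\}.
\end{equation}
These sets are deterministic. Any cluster of $\cC$ not contained in $A_t$ is at distance at least $4$ from $A_t$.

Fix $s$, and assume that the clusters of $\cC$ inside $A_s\setminus A_0$ are harmless. Then each $A_{t+1}\setminus A_t$ with $t<s$ is harmless, so $k_t=k(A_t)$ is nonincreasing for $t\le s$. Let $n$ be the number of cells of $A_s$, and let $\cF_t$ be generated by $\xi|_{N_1(A_t)}$. The aim of this section is the following estimate.

\begin{prop}\label{prop:drop}
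Let $p$ and $R_0$ be large, depending on $d$. There are $\alpha\ge R^{-C}$ and $s_0\le R^C$, depending only on $d$ and $R$, such that for $s\ge s_0$ and $n\le s^{3d}$,
\[
\prob\big[k_s\ge1\text{ and }k_s>k_0-\alpha s\big]\le e^{-\alpha s}.
\]
\end{prop}

\subsection{An auxiliary Green's function}

Fix $t\le s-2$ and condition on $\cF_t$. Write $A=A_t$ and $D=A_s$, let $P$ be the projection of Lemma \ref{lem:index} for $A$, and define the \emph{layer}
\[
L=N_2(A)\setminus N_1(A).
\]
The variables $\xi|_L$ are still independent and uniform. The cells of $N_1(L)$ lie in $D\setminus(A\cup\cC)$.

Partition $D$ into $A$, the clusters of $\cC$ in $D\setminus A$, and single cells. Let $X$ be the complement in the torus of the union of the sets $A'^\circ$, over all parts $A'$. Put $\Pi=P+\one_{D^c}$. This is a real orthogonal projection supported in $X$.

\begin{lemma}\label{lem:green}
For every $\xi$ and $g\in\ell^2(X)$, the equation $(h+\im\Pi)u=g$ has a solution, and $Gg=u|_X$ does not depend on the choice of solution. The matrix $G=G_\xi$ is symmetric and $\|G\|\lesssim1$. Moreover:
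\begin{enumerate}
\item if $b\in\ran P$, then $\|Gb\|_{X\setminus N_2(A)}\lesssim\|Gb\|_L$;
\item if $z\in L$ and $g=0$ on $N_1(z)$, then $\|Gg\|_z\lesssim\Gamma^{-p}\|g\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $hu$ is supported in $X$. Then $u$ lies in the domain of the form of each part, and all parts other than $A$ are harmless. Summing \eqref{eq:glue} over the parts gives
\[
(\Gamma-1)\sum\big(\|u\|_z^2+\|u\|_{z'}^2\big)+\Gamma\inn_D(u)\le3^d\big(\Gamma^4\|hu\|^2+\|u\|^2_{D^c}+\Gamma\|Pu\|^2\big),
\]
where the sum runs over adjacent cells in different parts. Every cell of $X\cap D$ appears on the left. Thus
\begin{equation}\label{eq:apriori}
\|u\|_X\lesssim\|hu\|+\|\Pi u\|.
\end{equation}

If $(h\pm\im\Pi)u=g\in\ell^2(X)$, taking imaginary parts gives $\|\Pi u\|^2\le\|g\|\|u\|_X$. So \eqref{eq:apriori} implies $\|u\|_X\lesssim\|g\|$. In particular the kernels of $h+\im\Pi$ and of its adjoint consist of functions vanishing on $X$. This proves existence, uniqueness on $X$, and the norm bound. Symmetry follows from that of $h+\im\Pi$.

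For (1), let $\chi$ be the indicator of the sites at sup distance at least $2$ from the sites of $N_1(A)$. If $(h+\im\Pi)u=b$, then $(h+\im\Pi)(\chi u)=[h,\chi]u$. The right side is supported in $L$ and has norm at most $2d\|u\|_L$.

For (2), we have $hu=0$ on $N_1(z)\subset X$, and $z$ is good.
\end{proof}

For $t+m\le s$, an \emph{$m$-mode} is a function $u\in\cD_{A_{t+m}}$ with $q_{A_{t+m}}(u)<0$. For $b,b'\in\ran P$, define the symmetric bilinear form
\[
F(b,b')=b^{\mathsf T}b'-\im\,b^{\mathsf T}Gb'.
\]

\begin{lemma}\label{lem:mode}
An $m$-mode $u$ is an $m'$-mode for all $0\le m'\le m$, and $b=Pu$ is nonzero. If $m\ge C$, then $\|u\|_L>0$, and for all $b'\in\ran P$,
\[
\|u-\im Gb\|_L\lesssim\Gamma^{-m/2}\|u\|_L,\qquad|F(b,b')|\lesssim\Gamma^{-m/2}\|Gb\|_L\|Gb'\|_L.
\]
\end{lemma}

\begin{proof}
Let $y_j=-q_{A_{t+j}}(u)$ and $I_j=\bd_{A_{t+j}}(u)$. By \eqref{eq:mono} and the definition of the form,
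\[
y_j\ge y_{j+1}+(\Gamma-1)I_j\quad(j<m),\qquad y_j\le\Gamma I_j.
\]
Hence all $y_j$ are positive and $y_{j+1}\le y_j/\Gamma$. Since $y_0>0$, we have $Pu\neq0$. By \eqref{eq:glue}, $y_1\le-q_{N_2(A)}(u)\lesssim\|u\|_L^2$. It follows that $\|u\|_L>0$ and $I_{m-1}\lesssim\Gamma^{-m}\|u\|_L^2$.

Let $\tilde u=u\one_{A_{t+m-1}}$. Since $hu=0$ on $A_{t+m-1}$, the function $g=h\tilde u$ is supported in $X\setminus N_2(A)$, and $\|g\|\lesssim\Gamma^{-m/2}\|u\|_L$. Also $\Pi\tilde u=b$. Therefore
\[
\tilde u=Gg+\im Gb\quad\text{on }X.
\]
This proves the first estimate, and shows that $\|u\|_L\le2\|Gb\|_L$ for $m\ge C$. Pairing with $b'$ gives $F(b,b')=(Gb')^{\mathsf T}g$. Now use Lemma \ref{lem:green}(1).
\end{proof}

Suppose that $\xi$ and $\xi'$ differ only on $L$, and put $W=V_{\xi'}-V_\xi$. Then $|W|\le2\Gamma$, and
\begin{gather}
G_\xi-G_{\xi'}=G_{\xi'}WG_\xi=G_\xi WG_{\xi'},\label{eq:res}\\
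F_{\xi'}(b,b')-F_\xi(b,b')=\im\,(G_\xi b)^{\mathsf T}W(G_{\xi'}b').\label{eq:diff}
\end{gather}
By \eqref{eq:res}, for any set of sites $Y$ with $\supp W\subset Y\subset L$,
\begin{equation}\label{eq:comp}
\|G_{\xi'}b\|_Y\asymp\|G_\xi b\|_Y.
\end{equation}

\subsection{Lowering the index by one}

Let $i_0$ be a large integer depending only on $d$, and put
\[
T=5\max\{i_0,\lceil\log n/\log\Gamma\rceil\}.
\]

\begin{lemma}\label{lem:one}
There is $\alpha_0\in[R^{-C},1/5]$ such that, whenever $t+m\le s$,
\[
\prob[k_{t+m}=k_t\ge1\mid\cF_t]\le e^{-\alpha_0(m-T)}.
\]
\end{lemma}

\begin{proof}
We use induction on $m$, for all $t$ at once. We may assume that $m>T$ and $k_t\ge1$. Fix a nonzero $b\in\ran P$.

For $u$ with $\|u\|_L>0$, let $n_i(u)$ count the cells $z\in L$ with $\|u\|_z\ge\Gamma^{-i}\|u\|_L$. Say that $u$ has \emph{type $i_0$} if $n_{i_0}(u)\ge1$, and has \emph{type} $i>i_0$ if $n_i(u)\ge\Gamma^{3i/2}$. Every such $u$ has some type, since otherwise
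\[
1\le\sum_{i>i_0}\Gamma^{3i/2}\Gamma^{-2(i-1)}<1.
\]
Any type satisfies $5i\le T$. Let $\cE_i\in\cF_{t+5i}$ be the event that there is a $5i$-mode of type $i$ with $Pu=b$.

If $k_{t+m}=k_t$, then $P$ maps a maximal negative subspace for $A_{t+m}$ injectively into $\ran P$, and hence onto it. So some $m$-mode has $Pu=b$, and one of the events $\cE_i$ occurs.

\begin{cla}\label{cla:types}
With $\vartheta=|\Omega|^{-3^d}$, we have $\prob[\cE_{i_0}\mid\cF_t]\le1-\vartheta$, and $\prob[\cE_i\mid\cF_t]\lesssim\Gamma^{-i/2}$ for $i>i_0$.
\end{cla}

Assume the claim, and take $\alpha_0=\vartheta/(10i_0)$. For large $i_0$,
\[
\sum_i\prob[\cE_i\mid\cF_t]\,e^{5\alpha_0i}\le(1-\vartheta)e^{\vartheta/2}+\vartheta/2\le1.
\]
On $\cE_i$, apply the induction hypothesis from time $t+5i$, with $m-5i$ in place of $m$. Summing over $i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Claim \ref{cla:types}]
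Condition also on all variables outside $L$, and assume that $\cE_i$ is nonempty. Put $\varphi_\xi=G_\xi b$ and $f(\xi)=F_\xi(b,b)$. By Lemma \ref{lem:mode} and \eqref{eq:comp}, we may rescale $b$ so that $\|\varphi_\xi\|_L\asymp1$ for all $\xi$. On $\cE_i$, Lemma \ref{lem:mode} gives
\begin{equation}\label{eq:small}
|f(\xi)|\lesssim\Gamma^{-5i/2}.
\end{equation}
It also gives $\|\varphi_\xi\|_z\gtrsim\Gamma^{-i}$ for at least one cell $z\in L$ if $i=i_0$, and for at least $\Gamma^{3i/2}$ cells if $i>i_0$.

Let $\sigma_z(\xi)$ be the diameter of the set of values of $f$ obtained by varying $\xi_z$. It does not depend on $\xi_z$. By \eqref{eq:diff} and \eqref{eq:comp},
\begin{equation}\label{eq:osc}
\sigma_z(\xi)\asymp\|\varphi_\xi\|_z^2.
\end{equation}
For the lower bound, set $\xi_z=\omega_0$ and apply (F) at a site of $z$ where $|\varphi|$ is largest.

\medskip\noindent\textbf{Case 1: $i=i_0$.} Choose $\xi^0\in\cE_{i_0}$ and $z\in L$ with $\|\varphi_{\xi^0}\|_z\gtrsim\Gamma^{-i_0}$. Let $Y=L\cap N_1(z)$. For any $\xi$ we have $\varphi_{\xi^0}=\varphi_\xi+G_{\xi^0}(V_\xi-V_{\xi^0})\varphi_\xi$. Split the source into its parts on $Y$ and off $Y$. By Lemma \ref{lem:green}(2),
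\[
\Gamma^{-i_0}\lesssim\|\varphi_\xi\|_Y+\Gamma^{-p}.
\]
We require $p\ge i_0+C$. Then every $\xi$ has a cell $y\in Y$ with $\sigma_y(\xi)\gtrsim\Gamma^{-2i_0}$. For large $i_0$ this exceeds twice the bound in \eqref{eq:small}. So, whatever the variables off $Y$, some assignment on $Y$ lies outside $\cE_{i_0}$. That assignment has probability at least $\vartheta$.

\medskip\noindent\textbf{Case 2: $i>i_0$.} We show that for every $\tau>0$,
\begin{equation}\label{eq:ibp}
\E\Big[\one_{\{|f|\le\tau/32\}}\,\#\{z\in L:\sigma_z\ge\tau\}\Big]\lesssim\tau^{-1/2}.
\end{equation}
This suffices. Indeed, for $\tau=\Gamma^{-2i-C}$, \eqref{eq:small} and \eqref{eq:osc} show that the integrand is at least $\Gamma^{3i/2}$ on $\cE_i$.

Let $\E_z$ denote the average over $\xi_z$. Put
\[
\partial_z=1-\E_z,\qquad\zeta_z=\frac{\partial_zf}{\max(\tau,\sigma_z)}.
\]
Let $g(w)$ be the point of the closed unit disc nearest to $4w/\tau$. If $f'$ is the value of $f$ after resampling $\xi_z$, then
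\[
\E\operatorname{Re}\big[\overline{g(f)}\,\zeta_z\big]=\frac12\,\E\,\frac{\operatorname{Re}\big[\overline{(g(f)-g(f'))}\,(f-f')\big]}{\max(\tau,\sigma_z)}.
\]
The numerator is nonnegative, because projection onto a convex set is monotone. Suppose that $|f|\le\tau/32$ and $\sigma_z\ge\tau$. Then some letter gives $|f-f'|\ge\sigma_z/2$. For this letter $g(f')=f'/|f'|$, while $|g(f)|\le1/8$, so the numerator is at least $\frac34|f-f'|$. Summing over $z$, the left side of \eqref{eq:ibp} is at most $6|\Omega|\,\E|\sum_z\zeta_z|$.

It remains to prove $\E|\sum_z\zeta_z|^2\lesssim1/\tau$. The $\partial_z$ are commuting orthogonal projections and $\partial_z\zeta_z=\zeta_z$. Hence
\begin{equation}\label{eq:div}
\E\Big|\sum_z\zeta_z\Big|^2=\E\sum_z|\zeta_z|^2+\E\sum_{y\ne z}\partial_y\zeta_z\,\overline{\partial_z\zeta_y}.
\end{equation}
The first sum is at most $\sum_z\sigma_z/\tau\lesssim1/\tau$.

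For the second sum, fix $\xi$ and $y\ne z$. Write $a_z=\|\varphi_\xi\|_z$ and $\gamma=\gamma_{yz}=\|\one_yG_\xi\one_z\|$. Suppose that $\xi'$ differs from $\xi$ only at $y$ and $z$. Applying \eqref{eq:res} one cell at a time gives $\|\one_yG_{\xi'}\one_z\|\lesssim\gamma$, and then
\[
\|\varphi_{\xi'}\|_z\lesssim a_z+\gamma a_y,\qquad\|\varphi_{\xi'}\|_y\lesssim a_y+\gamma a_z.
\]
A further change at $y$ moves $\varphi_{\xi'}|_z$ by $\lesssim\gamma(a_y+\gamma a_z)$. By \eqref{eq:diff}, all mixed second differences of $f$ in the variables $\xi_y,\xi_z$ are therefore $\lesssim J$, where
\[
J=\gamma(a_y+\gamma a_z)(a_z+\gamma a_y).
\]
Thus changing $\xi_y$ changes both $\partial_zf$ and $\sigma_z$ by $\lesssim J$. Since $|\zeta_z|\le1$, we obtain
\[
|\partial_y\zeta_z|\lesssim\min\Big\{1,\frac{J}{\max(\tau,a_z^2)}\Big\},
\]
and likewise with $y$ and $z$ interchanged.

Assume by symmetry that $a_z\le a_y$, and recall that $\gamma\lesssim1$. If $a_z\le\gamma a_y$, then $J\lesssim\gamma^2a_y^2$, and $|\partial_y\zeta_z||\partial_z\zeta_y|\lesssim J/\tau$. Otherwise $J\lesssim\gamma a_ya_z$, and the same product is $\lesssim J^2/(a_z^2\tau)$. In both cases it is $\lesssim\gamma_{yz}^2(a_y^2+a_z^2)/\tau$. Finally,
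\[
\sum_z\gamma_{yz}^2\le\|\one_yG_\xi\|_{\mathrm{HS}}^2\le R^d\|G_\xi\|^2\lesssim1,\qquad\sum_ya_y^2\lesssim1.
\]
So the second sum in \eqref{eq:div} is also $\lesssim1/\tau$.
\end{proof}

\subsection{Lowering a large index}

\begin{lemma}\label{lem:many}
If $t+T\le s$ and $1\le j\le k_t/2$, then $\prob[k_{t+T}\ge k_t-j\mid\cF_t]\lesssim j/k_t$.
\end{lemma}

\begin{proof}
Condition on all variables outside $L$. By \eqref{eq:comp}, the subspace $\{b\in\ran P:\|G_\xi b\|_L=0\}$ does not depend on $\xi$. Let $Z$ be the quotient of $\ran P$ by this subspace, with the Hilbert norm $\|G_{\xi^0}b\|_L$ for some fixed $\xi^0$. Then $\dim Z\le k_t$. The functionals $\psi_x^\xi(b)=(G_\xi b)(x)$, for sites $x\in L$, satisfy
\begin{equation}\label{eq:frame}
\sum_{x\in L}|\psi_x^\xi(b)|^2\asymp\|b\|_Z^2.
\end{equation}

For each $\xi$, choose a maximal negative subspace for $A_{t+T}$. By Lemma \ref{lem:mode}, $P$ maps it injectively onto a subspace $K_\xi\subset Z$ of dimension $k_{t+T}(\xi)$. Define
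\[
w_z(\xi)=\sum_{x\in z}\|\psi_x^\xi\|^2,\qquad w_z^\perp(\xi)=\sum_{x\in z}\big\|\psi_x^\xi|_{K_\xi^\perp}\big\|^2.
\]

Suppose that $V_\xi$ and $V_{\xi'}$ differ only at $x$, by at least $1/\Gamma$. By \eqref{eq:diff}, the symmetry of $F$, and Lemma \ref{lem:mode} for both configurations,
\[
\big\|\psi_x^\xi|_{K_\xi}\big\|\cdot\big\|\psi_x^{\xi'}|_{K_{\xi'}}\big\|\lesssim\Gamma^{-T/2}\le1/n.
\]
So one of the two factors has square $\lesssim1/n$. By \eqref{eq:comp}, $\|\psi_x^\xi\|\asymp\|\psi_x^{\xi'}\|$, and $w_z$ changes by at most a factor $\Gamma^C$ when $\xi_z$ changes. Applying (F) at each site of $z$, we conclude that for every $\xi$,
\begin{equation}\label{eq:lev}
w_z(\xi)\lesssim\frac1n+\sum_{\omega\in\Omega}w_z^\perp(\xi^{z\to\omega}),
\end{equation}
where $\xi^{z\to\omega}$ is $\xi$ with $\xi_z$ replaced by $\omega$.

Let $\cA_j=\{k_{t+T}\ge k_t-j\}$. If $\xi\in\cA_j$, then $\xi^{z\to\omega}\in\cA_{j+2}$ by Lemma \ref{lem:index}(1). By \eqref{eq:frame}, we have $\sum_zw_z\gtrsim k_t$ on $\cA_j$, and $\sum_zw_z^\perp\lesssim j+2$ on $\cA_{j+2}$. Sum \eqref{eq:lev} over $z\in L$ and integrate over $\cA_j$. This gives $k_t\prob[\cA_j]\lesssim1+|\Omega|(j+2)$.
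\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:drop}]
Since $n\le s^{3d}$, we have $T\le C(1+\log s/\log\Gamma)$. Let $t_*=\lfloor s/2\rfloor$ and $M=\lfloor\alpha_0s/(8T)\rfloor$.

Consider the successive waiting times for a decrease of $k_t$ after time $t_*$. Truncate them at time $s+1$, and set them to zero once the index vanishes. By Lemma \ref{lem:one}, each waiting time $\tau$ satisfies, conditionally on the past,
\[
\E e^{\alpha_0\tau/2}\le3e^{\alpha_0T/2}\le e^T.
\]
If $k_s\ge1$ and there are fewer than $M$ decreases, the first $M$ waiting times add up to more than $s/2$. Hence
\begin{equation}\label{eq:second}
\prob\big[k_s\ge1\text{ and }k_s>k_{t_*}-M\big]\le e^{TM-\alpha_0s/4}\le e^{-\alpha_0s/8}.
\end{equation}

Let $C_1$ be a large constant depending on $d$. If $s\le\Gamma^{C_1}$, then $T$ is bounded in terms of $d$. In this case \eqref{eq:second} proves the proposition, with $\alpha=c\alpha_0$ and $s_0$ a large power of $R$.

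Suppose now that $s>\Gamma^{C_1}$. Then $T\le C\log s$, and $M\ge\sqrt s$ if $s_0$ is a large enough power of $R$. Take $m=\lfloor t_*/T\rfloor$ consecutive blocks of $T$ steps in $[0,t_*]$. Call a block \emph{idle} if it starts with index at least $\sqrt s$ and lowers the index by at most $T$. By Lemma \ref{lem:many}, each block is idle with conditional probability at most $\Gamma^CT/\sqrt s\le s^{-1/4}$, if $C_1$ is large. So at least half of the blocks are idle with probability at most $(2s^{-1/8})^m\le e^{-cs}$.

Outside this event, either $k_{t_*}\le k_0-s/5$ or $k_{t_*}<\sqrt s$. In the second case $k_s=0$, unless the event in \eqref{eq:second} occurs. This completes the proof.
\end{proof}

\section{Recursive construction: proof of Proposition \ref{prop:part}}\label{sec:rec}

Increasing $s_0$ if necessary, we assume that it is an integer with $R^{d+1}/\alpha\le s_0\le R^C$. Put $s_j=2^js_0$.

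\subsection{The partition}

Reveal $U$. Let $\cC_0$ be the set of bad cells, call all its clusters \emph{active}, and reveal $\xi$ on $N_1(\cC_0)$.

In round $j\ge1$, start from the union of the active clusters of $\cC_{j-1}$, and perform $s_j$ steps of \eqref{eq:grow} with $\cC=\cC_{j-1}$. Add the resulting set to $\cC_{j-1}$ to obtain $\cC_j$. The clusters of the resulting set are clusters of $\cC_j$; we call them the \emph{new} clusters of round $j$. All other clusters of $\cC_j$ are harmless clusters inherited from $\cC_{j-1}$. Reveal $\xi$ on $N_1(\cC_j)$, and call a cluster of $\cC_j$ \emph{active} if its index is positive.

An active cluster of $\cC_j$, $j\geq1$, contains a ball of radius $2s_j$ and is not the whole torus. So there is a first $J$ for which $\cC_J$ has no active cluster. The clusters of $\cC_J$ and the single cells outside $\cC_J$ form a partition into harmless sets. This is the partition of Proposition \ref{prop:part}.

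For a new cluster $A$ of round $j$, let $k^-(A)$ be the sum of the indices of the active clusters of $\cC_{j-1}$ inside $A$. By subadditivity, $k(A)\le k^-(A)$. Call $A$ \emph{slow} if
\[
\diam A\le s_j^2,\qquad k(A)\ge1,\qquad k(A)>k^-(A)-\alpha s_j.
\]
The new clusters are determined before the variables of round $j$ are revealed. Each arises by $s_j$ steps of \eqref{eq:grow} from the active clusters that it contains, and their neighborhoods $N_1(A)$ are disjoint. By Proposition \ref{prop:drop}, given the earlier rounds, they are slow independently, each with probability at most $e^{-\alpha s_j}$.

For a fixed set $S$ of cells, define
\[
Y(S)=\sum_{j\ge1}s_j\,\#\{\text{slow clusters of round $j$ that meet }S\}.
\]
At most $|S|$ new clusters meet $S$ in each round. Successive conditioning therefore gives
\begin{equation}\label{eq:mgf}
\E\big[e^{Y(S)/s_0}\mid U\big]\le\prod_{j\ge1}\big(1+e^{s_j/s_0-\alpha s_j}\big)^{|S|}\le2^{|S|}.
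\end{equation}

\subsection{A tree through the bad cells}

\begin{lemma}\label{lem:tree}
For every cell $y$ there are a set $S\subset\cC_0$ and a tree of cells containing $S\cup\{0,y\}$, whose edges have length at most $3$ and whose number of edges $\ell$ satisfies
\[
\ell\le2\rho(0,y)+C_2\big(s_0|S|+Y(S)\big).
\]
Here $C_2$ depends only on $d$.
\end{lemma}

\begin{proof}
Let $\cG_j$ be the multigraph whose vertices, called \emph{parts}, are the clusters of $\cC_j$ and the single cells outside $\cC_j$. Its edges are the pairs of cells at distance at most $3$ that lie in different parts.

We construct trees $\cT_j\subset\cG_j$ and sets of cells $Z_j$ by downward induction. Write $\cM_j$ for the set of vertices of $\cT_j$ that are active clusters. For $j\ge1$, write $\cN_j\supset\cM_j$ for the set of vertices that are new clusters of round $j$. We maintain two properties: $\cT_j$ contains every part meeting $Z_j$, and each leaf of $\cT_j$ either meets $Z_j$ or belongs to $\cM_j$.

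Start with $Z_J=\{0,y\}$, and let $\cT_J$ be a shortest path between the parts containing $0$ and $y$. Given $\cT_j$, form $Z_{j-1}$ by adding to $Z_j$, for each $A\in\cN_j$, two cells of $A$ at distance $\diam A$. Then replace each vertex $A\in\cN_j$ by a tree of $\cG_{j-1}$ inside $A$, with the fewest possible edges, that contains
\begin{itemize}
\item all active clusters of $\cC_{j-1}$ in $A$;
\item all parts in $A$ that meet $Z_{j-1}$ or contain an endpoint of an edge of $\cT_j$.
\end{itemize}
The result $\cT_{j-1}$ is a tree with the two required properties. The set $\cM_{j-1}$ consists of all active clusters of $\cC_{j-1}$ contained in members of $\cN_j$. In particular $|\cN_j|\le|\cM_{j-1}|$.

We count the added edges. By \eqref{eq:grow}, every part in $A$ is joined within $A$ to an active cluster by at most $2s_j$ edges. Since $A$ is connected in $\cG_{j-1}$, its active clusters can be joined to one another using at most $4s_j+1$ edges for each of them. In a tree, the sum of $(\deg-2)_+$ over the vertices is at most the number of leaves. So the degrees of the vertices in $\cN_j$ add up to at most $3|\cN_j|+|Z_j|$. Hence this step adds at most
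\[
Cs_j\big(|\cM_{j-1}|+|Z_j|\big)
\]
edges, and it adds none if $\cM_{j-1}$ is empty. We have $|Z_j|\le2+2\sum_{i>j}|\cM_{i-1}|$ and $\sum_{j<i}s_j\le s_i$. Therefore all the steps together add at most $C\sum_{j\ge1}s_j|\cM_{j-1}|$ edges.

Let $S$ be the union of the clusters in $\cM_0$. Replace each of these clusters by a spanning tree of its cells. We obtain a tree $\cT$ of cells, with
\begin{equation}\label{eq:length}
\ell\le\rho(0,y)+Cs_0|S|+C\sum_{j\ge1}s_j|\cM_j|.
\end{equation}
Each $A\in\cM_j$ with $j\ge1$ is of at least one of the following three kinds.

\emph{Clusters with $\diam A>s_j^2$.} The part of $\cT$ inside $A$ is connected and contains two cells at distance $\diam A$. So there are at most $3\ell/s_j^2$ such clusters in $\cM_j$. Their contribution to the sum in \eqref{eq:length} is at most $3\ell/s_0$.

\emph{Clusters with $k^-(A)-k(A)\ge\alpha s_j$.} Since $\cM_j\subset\cN_j$, we can telescope:
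\[
\sum_{j\ge1}\sum_{A\in\cN_j}\big(k^-(A)-k(A)\big)
=\sum_{j\ge1}\Big(\sum_{A\in\cM_{j-1}}k(A)-\sum_{A\in\cN_j}k(A)\Big)
\le\sum_{A\in\cM_0}k(A)\le R^d|S|.
\]
All terms on the left are nonnegative. So these clusters contribute at most $R^d|S|/\alpha\le s_0|S|$.

\emph{Slow clusters.} Each member of $\cM_j$ contains a member of $\cM_{j-1}$, and hence meets $S$. So these clusters contribute at most $Y(S)$.

Insert these bounds in \eqref{eq:length}. Since $s_0\ge R_0$ is large, the term $3C\ell/s_0$ can be absorbed into the left side.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:part}]
A cell is bad with probability at most $R^{(d+1)3^d-p}$. Any $K$ cells include at least $K/5^d$ with disjoint neighborhoods $N_1(z)$. So, for large $p$, any $K$ given cells are all bad with probability at most $\varepsilon^K$, where $\varepsilon=R^{d+1-p/5^d}$.

Suppose that $\rho(0,y)\le|y|/12$, and take $S$ and $\ell$ from Lemma \ref{lem:tree}. Since $\ell\ge|y|/3$, we have $2\rho(0,y)\le\ell/2$. A walk around the tree lists $S$ as $z_1,\dots,z_K$, with $\sum_i|z_i-z_{i-1}|\le6\ell$ and $z_0=0$. Setting $\beta=1/(24C_2s_0)$, we get
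\[
\frac{Y(S)}{s_0}\ge\frac{\ell}{2C_2s_0}-K\ge\beta\Big(|y|+\sum_{i=1}^K|z_i-z_{i-1}|\Big)-K.
\]
Apply \eqref{eq:mgf} and Markov's inequality to each fixed list of distinct cells, and sum over the lists. This yields
\[
\prob\big[\rho(0,y)\le|y|/12\big]\le e^{-\beta|y|}\sum_{K\ge0}\Big(2e\,\varepsilon\sum_ze^{-\beta|z|}\Big)^K.
\]
The inner sum is at most $(C/\beta)^d\le R^C$, with $C$ independent of $p$. We now fix $p$ so large that the ratio of the geometric series is at most $1/2$.
\end{proof}

\begin{appendices}

\section{The initial scale}\label{app:init}

We apply Theorem \ref{thm:crit} to the law of $\delta V$. Let $B'$ be the set of sites whose neighbors all lie in $B$, let $\partial B'$ be its inner boundary, and let $H_{B'}$ be the restriction of $H$ to $B'$. Applying $(H_{B'}-E)^{-1}$ to the equation for $u|_{B'}$ shows that the inequality for $u$ in \eqref{eq:good} holds if
\begin{equation}\label{eq:init}
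\|(H_{B'}-E)^{-1}\|\le\Gamma,\qquad\|\one_Q(H_{B'}-E)^{-1}\one_{\partial B'}\|\le\Gamma^{-p}/(2d).
\end{equation}

The Combes--Thomas estimate \cite[Theorem 11.2]{Kir08} says that if $E$ is at distance at least $\tau\in(0,1]$ from the spectrum of $H_{B'}$, then
\[
|(H_{B'}-E)^{-1}(x,y)|\le2\tau^{-1}e^{-\tau|x-y|/(12d)}.
\]
So, for large $R$ and $\Gamma=\exp(R^{1/4})$, condition \eqref{eq:init} follows from $H_{B'}\ge E+R^{-1/2}$. In the next two proofs we use this value of $\Gamma$. There \eqref{eq:nondeg} holds for large $R$, and by \eqref{eq:moment} we have $\max_B|\delta V|\le\Gamma$ with probability at least $1-\exp(-R^c)$. Functions on $B'$ are extended by zero, so that $\langle u,-\Delta u\rangle=\|\nabla u\|^2$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $b>0$ with $\mu([b,\infty))>0$, and tile $\Z^d$ by cubes of side $\lfloor R^{1/8}\rfloor$. With probability at least $1-\exp(-R^c)$, in every cube meeting $B$ the fraction of sites with $V\ge b$ is at least $\mu([b,\infty))/2$. The Poincar\'e inequality on each cube then gives
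\[
\|u\|^2\le CR^{1/4}\|\nabla u\|^2+C\langle u,\delta Vu\rangle.
\]
Hence $H_{B'}\ge cR^{-1/4}\ge2R^{-1/2}$ for large $R$. Take $\lambda_*=R^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}(i)]
Take $R=\lceil\delta^{-4}\rceil$ and $W=V-\E V(0)$. It suffices to show that, with probability at least $1-\exp(-\delta^{-c})$, every real $u$ supported in $B'$ satisfies
\begin{equation}\label{eq:weak}
\delta|\langle u,Wu\rangle|\le\|\nabla u\|^2+C\delta^2\|u\|^2.
\end{equation}

Let $W_j$ be the average of $W$ over dyadic cubes of side $2^j$. On each dyadic cube of side $2^{j+1}$, let $w_j$ equal the maximum of $|W_j|$ on that cube. Choose $J$ and a power of two $l$ so that $2^J$ and $l$ are within a factor $2$ of $\delta^{-1}$ and $\delta^{-1/10}$ respectively. Since $d\ge3$, Hoeffding's inequality gives the following with the required probability, on all cubes meeting $B$:
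\begin{itemize}
\item $w_j\le2^{-5j/4}$ when $l^{1/10}\le2^j\le2^J$;
\item the average of $w_j^2$ over each dyadic cube of side $l$ is at most $C2^{-5j/2}$ when $2^j<l^{1/10}$.
\end{itemize}
In the second case, the Poincar\'e inequality gives $\|w_ju\|\le C2^{-5j/4}\|u\|+Cl\|\nabla u\|$.

The function $W_j-W_{j+1}$ has mean zero on each dyadic cube of side $2^{j+1}$, and is bounded by $2w_j$. Apply the $\ell^1$ Poincar\'e inequality to $u^2$ on these cubes. Together with $|W_J|\le C\delta$, this yields
\[
|\langle u,Wu\rangle|\le C\|\nabla u\|\sum_{j<J}2^j\|w_ju\|+C\delta\|u\|^2
\le C\|\nabla u\|\|u\|+Cl^2\|\nabla u\|^2+C\delta\|u\|^2.
\]
For small $\delta$ this implies \eqref{eq:weak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}(ii)]
Fix an integer $R\ge\max(R_0,10p)$, and put $p_0=R^{-p}(3R)^{-d}/4$ and $\Gamma=\delta^2$. Taking $a$ to be the lower quartile of the law of $\delta V$ gives \eqref{eq:nondeg} for large $\delta$.

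As $\delta\to\infty$, the quantity $\sup_E\mu\{v:|\delta v-E|\le\sqrt\delta\}$ tends to the largest mass of an atom. So for large $\delta$ and every $E$, with probability at least $1-R^{-p}$ we have $|\delta V|\le\Gamma$ and $|\delta V-E|>\sqrt\delta$ on $B$. The Neumann series then bounds the two norms in \eqref{eq:init} by $1$ and $(C/\sqrt\delta)^{R-1}$ respectively. This suffices for large $\delta$.
\end{proof}

\section{Deducing strong localization from the fixed-energy estimate}\label{app:loc}

The passage from one energy to an interval is in the spirit of \cite{ETV10,Chu12}. Here we compare endpoints of intervals, so no further Wegner estimate is needed. The remaining arguments are standard; see \cite{vDK89,Kir08}.

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Let $c,C$ be the constants of Theorem \ref{thm:fixed}.

\emph{Property (c).} Let $u=\one_{[E-\eta,E+\eta]}(H)\one_0$. Then $u(0)=\|u\|^2\le1$ and $\|(H-E)u\|\le\eta\|u\|$. On the event \eqref{eq:fixed} we obtain $\|u\|\le e^{Cr}\eta+e^{-cr}$. For small $\eta$, choose $r=\lfloor|\log\eta|/(C+c)\rfloor$. Then $\E u(0)\le5e^{-cr}$, which proves (c).

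\emph{A two-box estimate.} On $\ell^2(\Lambda_{r+1}(x))$, consider the positive definite form
\[
M_E(u)=e^{2Cr}\|(H-E)u\|^2_{\Lambda_r(x)}+e^{-2cr}\|u\|^2.
\]
Put
\[
\theta(E)=\sup_{u\ne0}\frac{|u(x)|^2}{M_E(u)}=M_E^{-1}(x,x),\qquad\cB_x(r)=\{E\in I:\theta(E)\ge3\}.
\]
Theorem \ref{thm:fixed} gives $\prob[E\in\cB_x(r)]\le e^{-cr}$ for each $E\in I$. The function $\theta$ is rational, of degree $O(r^d)$, and has no real poles. So $\cB_x(r)$ is a union of $O(r^d)$ closed intervals, some of which may be points. It depends only on $V|_{\Lambda_r(x)}$.

For distant $x,y$, take $r=\lfloor|x-y|/3\rfloor$. Then $\cB_x(r)$ and $\cB_y(r)$ are independent. If they meet, a left endpoint of one of them lies in the other. Conditioning on each set in turn gives
\begin{equation}\label{eq:two}
\prob[\cB_x(r)\cap\cB_y(r)\ne\emptyset]=O(r^de^{-cr}).
\end{equation}
If $Hu=Eu$ and $E\in I\setminus\cB_y(r)$, then
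\begin{equation}\label{eq:reg}
|u(y)|\le2e^{-cr}\|u\|_{\Lambda_{r+1}(y)}.
\end{equation}

\emph{Property (a).} By Borel--Cantelli, almost surely for every $x$ the event in \eqref{eq:two} occurs for only finitely many $y$. Let $u$ be a nonzero polynomially bounded solution with $E\in I$, and choose $x$ with $u(x)\ne0$. Then $E\in\cB_x(r)$ for all large $r$. So \eqref{eq:reg} holds for all distant $y$, and $u$ decays exponentially. Spectrally almost every energy has a nonzero polynomially bounded solution \cite[Section 7]{Kir08}. Hence the spectrum in $I$ is pure point.

\emph{Property (b).} Let $(u_n)$ be an orthonormal basis of $\ran\one_I(H)$ consisting of eigenfunctions. The supremum in (b) is at most $\sum_n|u_n(x)||u_n(y)|$, which is at most $1$. Outside the event in \eqref{eq:two}, each $u_n$ satisfies \eqref{eq:reg} at $x$ or at $y$. By the Cauchy--Schwarz and Bessel inequalities, the sum is then at most $4e^{-cr}|\Lambda_{r+1}|^{1/2}$. Taking expectations proves (b).
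\end{proof}

\end{appendices}

\end{document}
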